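\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\rmI}{\mathrm{I}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\hive}{\mathbf{h}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Constructing a canonical measure-preserving map from sums of self-adjoint matrices to hives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Knutson--Tao Theorem says that three sequences are the spectra of self-adjoint matrices $A$, $B$ and $A+B$ exactly when they form the boundary of a hive. When $B$ has rank one, the hive is a single eigenstep and can be read off from the matrices. For general $B$, Knutson and Tao asked in 2001 for a canonical measure-preserving map from matrices to hives, preferably one that sends direct sums to overlays of honeycombs. We construct such a map. The idea is to regard $A$, $B$ and $A+B$ as the sides of an infinitesimal triangle of inner products, and to enlarge this triangle by an explicit differential equation. The hive records the growth rates of the coefficients of a determinant. The map is continuous and onto, and it sends a random pair of matrices with three given spectra to a uniformly distributed hive. Running the equation backwards constructs matrices from hives, and gives a direct proof of the Knutson--Tao Theorem.
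\end{abstract}

\section{Introduction}

Let $\alpha$, $\beta$ and $\gamma$ be nonincreasing sequences of $N$ real numbers. The constructive form of Horn's problem is the following.

\begin{problem}\label{prob}
Construct all $N\times N$ self-adjoint matrices $A$ and $B$ such that $A$, $B$ and $A+B$ have spectra $\alpha$, $\beta$ and $\gamma$.
\end{problem}

When $B$ has rank one, this problem is governed by interlacing. Iterating that case leads to \emph{eigensteps}, the spectra of the partial frame operators of a sequence of vectors. Cahill, Fickus, Mixon, Poteet and Strawn~\cite{CFMPS} showed how to recover frames from their eigensteps. Fickus, Mixon, Poteet and Strawn~\cite{FMPS} then parametrized the polytope of eigensteps, and so constructed all self-adjoint matrices with a given spectrum and diagonal. This theory rests on an explicit map from matrices onto a polytope. In the complex case that map also preserves measure, which makes it useful for sampling~\cite{FS}.

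Summands of higher rank arise, for example, for fusion frames~\cite{BLR}. Here the polytope is known, but the map has been missing. To describe the polytope, let $\calT$ be the set of triples $\mu=(i,j,k)$ of nonnegative integers with sum $N$. We write the entries of an array on $\calT$ as either $h_\mu$ or $h_{ij}$.

\begin{definition}\label{def.hive}
The \textbf{slack} $\sigma(h)$ of a real array on $\calT$ is the least of the numbers
\[
h_{\nu+e_a+e_c}+h_{\nu+e_b+e_c}-h_{\nu+e_a+e_b}-h_{\nu+2e_c},
\]
where $\nu$ is a triple of nonnegative integers with sum $N-2$ and $\{a,b,c\}=\{1,2,3\}$. A \textbf{hive} is an array with $h_{00}=0$ and $\sigma(h)\geq0$. It is \textbf{strict} if $\sigma(h)>0$. The \textbf{boundary} $(\alpha,\beta,\gamma)$ of an array is given by
\[
\alpha_i=h_{i,0}-h_{i-1,0},\qquad
\beta_i=h_{0,N-i}-h_{0,N-i+1},\qquad
\gamma_i=h_{i,N-i}-h_{i-1,N-i+1}.
\]
\end{definition}

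For instance, $g_\mu:=ij+jk+ki$ is a hive for which all of the above numbers equal $1$. The \emph{honeycomb} of a hive is the corner locus, with multiplicities, of the function $v\mapsto\max_\mu(h_\mu+\mu\cdot v)$. Overlaying two honeycombs amounts to adding these functions. Combined with Klyachko's work~\cite{Kl98}, the results of~\cite{KT99} give:

\medskip
\textsc{Knutson--Tao Theorem.} \emph{Problem~\ref{prob} has a solution if and only if some hive has boundary $(\alpha,\beta,\gamma)$.}
\medskip

Knutson and Tao also observed that the volume of the polytope of such hives gives the probability density of $\gamma$~\cite{KT01}. Their proofs pass through representation theory and do not attach a hive to a given pair of matrices. At the end of~\cite{KT01} they asked for a canonical measure-preserving map from the solutions of Problem~\ref{prob} to honeycombs, ideally one that turns direct sums into overlays.

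We give such a map. For positive definite $X$ and $Y$, define the skew-adjoint matrix
\begin{equation}\label{eq.R}
R(X,Y):=\frac12\int_0^\infty\!\!\int_0^\infty G(XGY-YGX)G\,dx\,dy,
\qquad G:=(\rmI+xX+yY)^{-1}.
\end{equation}
Given self-adjoint $A$ and $B$, let $B_s$ solve
\begin{equation}\label{eq.ode}
\frac{dB_s}{ds}=\frac1s\big[R(e^{sA},e^{-sB_s}),\,B_s\big],\qquad B_0=B,
\end{equation}
and expand
\[
\det(\rmI+xe^{sA}+ye^{-sB_s})=\sum_{i,j}c_{ij}(s)\,x^iy^j.
\]
Throughout, $C$ denotes a constant that depends only on $N$ and may change from line to line. We also put $V(\lambda):=\prod_{a<b}(\lambda_a-\lambda_b)/(b-a)$. Our main result is:

\begin{theorem}\label{thm.main}
For all self-adjoint $A$ and $B$, equation~\eqref{eq.ode} has a unique smooth solution on $[0,\infty)$, and there is an array $\hive(A,B)$ with
\begin{equation}\label{eq.limit}
\Big|\hive_{ij}(A,B)-\frac1s\log c_{ij}(s)\Big|\leq\frac Cs\qquad\text{for all }s>0.
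\end{equation}
It has the following properties.
\begin{enumerate}
\item[(i)] $\hive(A,B)$ is a hive whose boundary consists of the spectra of $A$, $B$ and $A+B$. The map $\hive$ is continuous, positively homogeneous, and invariant under simultaneous unitary conjugation. It is also cyclically symmetric:
\[
\hive_{(i,j,k)}(-A-B,A)=\hive_{(k,i,j)}(A,B)-\Tr A.
\]
\item[(ii)] The honeycomb of $\hive(A_1\oplus A_2,B_1\oplus B_2)$ is the overlay of the honeycombs of $\hive(A_1,B_1)$ and $\hive(A_2,B_2)$.
\item[(iii)] Every hive equals $\hive(A,B)$ for some real symmetric $A$ and $B$.
\item[(iv)] Let $\alpha$ and $\beta$ be strictly decreasing. Let $A$ and $B$ be independent and uniformly distributed among the complex self-adjoint matrices with these spectra. Then $\hive(A,B)$ has density
\[
\frac{V(\gamma)}{V(\alpha)V(\beta)}
\]
on the polytope of hives with sides $\alpha$ and $\beta$, with respect to Lebesgue measure in the entries $\{h_{ij}\}_{i,j\geq1}$. In particular, conditioned on the spectrum $\gamma$ of $A+B$, it is uniformly distributed among the hives with boundary $(\alpha,\beta,\gamma)$.
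\end{enumerate}
\end{theorem}

Parts (i) and (iii) contain the Knutson--Tao Theorem, and their proofs use no representation theory. The proof of (iv) uses the Littlewood--Richardson rule once, to check a total mass.

The map can also be run backwards, in two steps like those of~\cite{FMPS}. For a matrix $Y$, write $Y_{[a,b]}$ for the principal submatrix on the indices $a,\dots,b$. Write $m_{ab}$ for the minor with rows $a,\dots,b-1$ and columns $a+1,\dots,b$.

\begin{theorem}\label{thm.construct}
There is a constant $\Lambda>0$, depending only on $N$, for which the following holds. Fix $s>0$.
\begin{enumerate}
\item[A.] Pick a hive $h$ and angles $\{\theta_{ab}\}_{1\leq a<b\leq N}$. Put $H:=sh+\Lambda g$.
\item[B.] Let $X$ be the diagonal matrix with $\det X_{[1,i]}=e^{H_{i0}}$. Let $Y$ be the unique positive definite matrix with $\det Y_{[i+1,i+j]}=e^{H_{ij}-H_{i0}}$ and $\arg m_{ab}=\theta_{ab}$. Put $A:=s^{-1}\log X$ and $B_s:=-s^{-1}\log Y$, and solve~\eqref{eq.ode} backwards to obtain $B:=B_0$.
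\end{enumerate}
Then $\hive(A,B)$ is entrywise within $C/s$ of $h$. Hence, as $s\to\infty$, the outputs have accumulation points, and each of these has hive exactly $h$.

Conversely, suppose that a pair has a strict hive, as almost every pair does. Then for all large $s$ it is unitarily equivalent to an output of this process, for some $h$ within $C/s$ of its own hive.
\end{theorem}

Unlike the eigenstep construction, this one involves a limit. We also do not determine the fibers of $\hive$, which we expect to be tori modulo conjugation when the hive is strict.

Several ingredients come from earlier work. Speyer~\cite{Sp} discovered that the logarithms of the coefficients of $\det(xX+yY+zZ)$ form a hive up to a bounded error, and used this to explain the role of hives in Horn's problem. Klyachko~\cite{Kl00} proved that the spectral problems for sums and for products are equivalent. Alekseev, Meinrenken and Woodward~\cite{AMW} realized this equivalence by a Moser flow. Flows of this type go back to Kashiwara and Vergne~\cite{KV}, and a result of Alekseev and Torossian~\cite{AT} suggested to us that the Jacobian of ours would be computable. Alekseev, Podkopaeva and Szenes~\cite{APS} combined the passage to products with a tropical limit to compare the additive problem with hives at the level of measures. Section~4 follows their strategy in different coordinates. Gelfand--Tsetlin patterns are obtained as a tropical limit in~\cite{ALL}.

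What is new here is the flow~\eqref{eq.ode}, together with the estimate~\eqref{eq.limit}. Along this flow the hive of \emph{each} pair converges, uniformly in the pair.

There are other approaches. Toric degenerations give continuous maps onto polytopes~\cite{HK}, but these depend on choices of degeneration and embedding. Danilov and Koshevoy~\cite{DK} proposed a variational formula for a hive. The Knutson--Tao Theorem has recently been revisited in~\cite{MPW}, and Franks~\cite{Fr} finds approximate solutions of Problem~\ref{prob} by operator scaling. To our knowledge, no earlier map is known to have both properties (ii) and (iv).

Section~2 collects three facts about triples of positive definite matrices. In Section~3 we interpret~\eqref{eq.ode} as the dilation of a triangle and prove that the limit exists. In Section~4 we compute the Jacobian of the flow, parametrize large triangles by hives and angles, and complete the proofs.

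\section{Preliminaries}

We assume $N\geq2$, since the case $N=1$ is trivial. We write $\|M\|$ for the Hilbert--Schmidt norm, and $\re M:=(M+M^*)/2$. We take logarithms only of matrices that are similar to positive definite ones. We first explain why a flow is needed.

\begin{example}
If $A$ and $B$ commute, then $R=0$ and $B_s=B$. The limit in~\eqref{eq.limit} is then an overlay of $N$ honeycombs of size one, as it should be. Now let $A$ and $B$ have generic eigenbases, and suppose we nevertheless freeze $B_s=B$. By the Cauchy--Binet formula, $s^{-1}\log c_{ij}$ tends to $(\alpha_1+\dots+\alpha_i)-(\beta_N+\dots+\beta_{N-j+1})$. This hive has third side $\alpha+\beta$, whatever the spectrum of $A+B$ may be. The flow turns the eigenvectors of $B_s$ so that this information is kept.
\end{example}

Let $X_1,X_2,X_3$ be positive definite, with indices taken modulo $3$. For $u\in\bbR^3$, put
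\[
S(u):=\sum_{m=1}^3e^{u_m}X_m,\qquad
L(u):=\log\det S(u)=\log\sum_{\mu\in\calT}c_\mu e^{\mu\cdot u},\qquad
q_m:=e^{u_m}S^{-1}X_m.
\]
Then $q_1+q_2+q_3=\rmI$, and
\begin{equation}\label{eq.derivs}
\partial_mL=\Tr q_m,\qquad \partial_mq_l=\delta_{ml}q_l-q_mq_l.
\end{equation}
The $q_m$ are functions on the plane $\Pi:=\bbR^3/\bbR(1,1,1)$. We give $\Pi$ the coordinates $(u_1,u_2)$ obtained by setting $u_3=0$. The area element $du=du_1du_2$ is invariant under cyclic permutations of the indices. So is
\[
F:=[q_1,q_2]=[q_2,q_3]=[q_3,q_1]=\partial_2q_1-\partial_1q_2.
\]
The matrices $Q_m:=S^{1/2}q_mS^{-1/2}$ are positive definite with sum $\rmI$. We put $\tilde F:=S^{1/2}FS^{-1/2}=[Q_1,Q_2]$ and $w_{ab}:=\Tr(Q_aQ_b)$.

It is standard that an array with $\sigma\geq0$ extends to a concave function that is affine on each small triangle of $\calT$. The first assertion of the next lemma is essentially due to Speyer~\cite{Sp}.

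\begin{lemma}\label{lem.concave}
We have $c_\mu>0$ and $\sigma(\log c)\geq-\log2$. Moreover,
\[
\Big|\log c_\mu-\inf_u\big(L(u)-\mu\cdot u\big)\Big|\leq C.
\]
\end{lemma}

\begin{proof}
The coefficient $c_\mu$ is $N!/\mu!$ times the mixed discriminant in which $X_m$ appears $\mu_m$ times, so it is positive. Fix $\nu$ as in Definition~\ref{def.hive}. Let $D(\cdot,\cdot)$ be the mixed discriminant with $N-2$ arguments filled according to $\nu$, and put $D_{ab}:=D(X_a,X_b)$. Alexandrov's inequality~\cite{Al} states that $D(Z,Z)D_{cc}\leq D(Z,X_c)^2$ for positive definite $Z$. Taking $Z=D_{bc}X_a+D_{ac}X_b$ gives $D_{ab}D_{cc}\leq2D_{ac}D_{bc}$. The factorials contribute a factor $(\nu_c+2)/(\nu_c+1)\geq1$ in our favor, so $\sigma(\log c)\geq-\log2$.

It follows that $H:=\log c+(\log2)g$ is concave. Therefore $H_\mu$ is the minimum over $u$ of $\max_{\mu'}(H_{\mu'}+\mu'\cdot u)-\mu\cdot u$. The maximum here is within $C$ of $L(u)$.
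\end{proof}

The second fact says that the total failure of the $q_m$ to commute is bounded, no matter how far apart the $X_m$ are.

\begin{lemma}\label{lem.mass}
$\int_\Pi\|\tilde F\|\,du\leq C$.
\end{lemma}

\begin{proof}
Put $w:=\min_{a\neq b}w_{ab}$. For any $a\neq b$ we have $\|\tilde F\|\leq2\|Q_aQ_b\|\leq2w_{ab}^{1/2}$, so $\|\tilde F\|\leq2w^{1/2}$. Consider the probabilities $p_\mu:=c_\mu e^{\mu\cdot u-L(u)}$. The second derivative of $L$ in a direction $\xi$ is the variance of $\xi\cdot\mu$, so~\eqref{eq.derivs} gives
\[
\operatorname{Var}(\xi\cdot\mu)=\sum_{a<b}w_{ab}(\xi_a-\xi_b)^2.
\]
Let $\mu^1$ and $\mu^2$ be the two most likely points, in that order. Let $\mu^3$ be the most likely point off the line through them. Choose $\xi\perp\mu^1-\mu^2$ with $\max_a\xi_a-\min_a\xi_a=1$. Then
\[
w\leq\operatorname{Var}(\xi\cdot\mu)\leq\sum_\mu p_\mu\big(\xi\cdot(\mu-\mu^1)\big)^2\leq Cp_{\mu^3}\leq Ce^{-\max\{|f_2(u)|,|f_3(u)|\}},
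\]
where $f_a:=\log(p_{\mu^a}/p_{\mu^1})$.

For any fixed noncollinear triple $(\mu^1,\mu^2,\mu^3)$, the map $(f_2,f_3)\colon\Pi\to\bbR^2$ is affine, and its determinant is a nonzero integer. Hence the integral of $e^{-\max\{|f_2|,|f_3|\}/2}$ over $\Pi$ is at most an absolute constant. Summing over all such triples proves the lemma.
\end{proof}

For fixed $X_m$, the condition number of $S(u)$ is bounded in $u$. Thus $F$ and $Fq_m$ are also integrable. The third fact evaluates the integral of $F$ over a sector. Fix $v\in\bbR^3$ and put
\[
W_l:=\{u\in\Pi:\ u_l-v_l=\min_a(u_a-v_a)\},\qquad
\kappa_m:=\log\big(S(v)^{-1}X_m\big).
\]

\begin{lemma}\label{lem.stokes}
$\int_{W_{m-1}}F\,du=\log(X_{m+1}^{-1}X_m)-\kappa_m+\kappa_{m+1}$.
\end{lemma}

\begin{proof}
By cyclic symmetry we may take $m=1$. After rescaling the $X_a$ we may take $v=0$, so that $W_3$ is the quadrant $u_1,u_2\geq0$. Since $S(u+te_a)=S(u)\big(\rmI+(e^t-1)q_a(u)\big)$, we have
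\[
\int_0^rq_a(u+te_a)\,dt=\log\big(S(u)^{-1}S(u+re_a)\big).
\]
Therefore the integral of $F=\partial_2q_1-\partial_1q_2$ over $[0,r]^2$ equals
\begin{multline*}
\log\big(S(0,r)^{-1}S(r,r)\big)-\log\big(S(r,0)^{-1}S(r,r)\big)\\
-\log\big(S(0,0)^{-1}S(r,0)\big)+\log\big(S(0,0)^{-1}S(0,r)\big).
\end{multline*}
As $r\to\infty$, the first line tends to $\log(\rmI+X_2^{-1}X_1)-\log(\rmI+X_1^{-1}X_2)=\log(X_2^{-1}X_1)$. The second line tends to $\kappa_2-\kappa_1$.
\end{proof}

\section{Dilation and the existence of hives}

Think of $X_1,X_2,X_3$ as the vertices of a triangle whose sides are the matrices $\log(X_{m+1}^{-1}X_m)$. We want to lengthen all three sides in proportion. The obstacle is that the sides do not sum to zero. Indeed, Lemma~\ref{lem.stokes} gives
\begin{equation}\label{eq.close}
\sum_{m=1}^3\log(X_{m+1}^{-1}X_m)=\int_\Pi F\,du=\Phi_1+\Phi_2+\Phi_3,
\qquad\Phi_m:=\int_\Pi Fq_m\,du.
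\end{equation}
However, $SF$ is skew-adjoint, and so
\begin{equation}\label{eq.skew}
X_mFq_m=e^{-u_m}q_m^*(SF)q_m\quad\text{is skew-adjoint.}
\end{equation}
Thus $\Phi_m$ is an infinitesimal rotation for the inner product $X_m$. This lets us close the stretched triangle by turning it slightly at each vertex. From now on, a prime on a function of $s$ denotes $s\,d/ds$.

\begin{definition}
\textbf{Generators} for $(X_1,X_2,X_3)$ are six matrices $K_m^\pm$ with
\begin{equation}\label{eq.gen}
K_m^+-K_m^-=\Phi_m,\qquad K_m^+-K_{m+1}^-=\log(X_{m+1}^{-1}X_m).
\end{equation}
A \textbf{dilation} is a smooth path of triples such that, at each $s>0$, we have $X_m'=\re(X_mK_m^\pm)$ for some generators.
\end{definition}

By~\eqref{eq.close}, generators exist, and they are unique up to adding one matrix to all six. By~\eqref{eq.skew}, the two signs give the same value of $\re(X_mK_m^\pm)$.

\begin{lemma}\label{lem.flow}
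Equation~\eqref{eq.ode} has a unique smooth solution on $[0,\infty)$ through any given value at any given time. The solution depends smoothly on the data, and
\begin{equation}\label{eq.triple}
(X_1,X_2,X_3):=(e^{sA},e^{-sB_s},\rmI)
\end{equation}
is a dilation. If $A$, $B$ and $A+B$ have spectra $\alpha$, $\beta$ and $\gamma$, then $X_1$, $X_2^{-1}$ and $X_2^{-1}X_1$ have spectra $e^{s\alpha}$, $e^{s\beta}$ and $e^{s\gamma}$.
\end{lemma}

\begin{proof}
The integrand in~\eqref{eq.R} and its derivatives in $X$ and $Y$ are locally uniformly $O((1+x+y)^{-3})$. Hence $R$ is smooth. Since $R(\rmI,\rmI)=0$, the right side of~\eqref{eq.ode} is smooth even at $s=0$. Since $R$ is skew-adjoint, $B_s$ stays on a compact unitary orbit, so solutions are global.

When $X_3=\rmI$, the substitution $x=e^{u_1}$, $y=e^{u_2}$ shows that $\Phi_3=2R(X_1,X_2)$. The generators with $K_3^+=0$ then have $K_1^-=\log X_1$ and $K_2^+=\log X_2-2R$. For these generators, the equations of a dilation read
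\begin{equation}\label{eq.gauge}
X_1'=X_1\log X_1,\qquad X_2'=X_2\log X_2+[R,X_2],\qquad X_3'=0.
\end{equation}
These are the equations that~\eqref{eq.triple} satisfies.

Finally, put $D:=X_2^{-1}X_1$. Since $K_1^+=K_2^-+\log D$ and $X_1\log D$ is self-adjoint, we find that $D'=\frac12[D,K_2^-]+D\log D$. It follows that $\Tr(s^{-1}\log D)^p$ is constant in $s$ for each positive integer $p$. As $s\to0$, we have $s^{-1}\log D\to A+B$.
\end{proof}

The next result is the key estimate. It says that, up to a bounded error, the graph of $L$ is simply being magnified.

\begin{theorem}\label{thm.estimate}
Along~\eqref{eq.triple}, for all $s>0$ and $v\in\bbR^3$,
\[
\big|L'(v)-L(v)+v\cdot\nabla L(v)\big|\leq C.
\]
\end{theorem}

\begin{proof}
We choose generators adapted to $v$. Split each sector $W_l$ into two chambers $W_l^m$, $m\neq l$, where $m$ is the index at which $u_m-v_m$ is largest. Omitting $du$, define
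\begin{gather*}
K_m:=\kappa_m+\int_{W_{m-1}^m}Fq_{m-1}-\int_{W_{m+1}^m}Fq_{m+1},\\
K_m^+:=K_m+\int_{W_{m-1}\cup W_m^{m+1}}Fq_m,\qquad
K_m^-:=K_m-\int_{W_{m+1}\cup W_m^{m-1}}Fq_m.
\end{gather*}
The last two regions partition $\Pi$, so $K_m^+-K_m^-=\Phi_m$. Also, by Lemma~\ref{lem.stokes},
\[
K_1^+-K_2^-=\kappa_1-\kappa_2+\int_{W_3}F(q_1+q_2+q_3)=\log(X_2^{-1}X_1),
\]
and the same holds cyclically. So these are generators. By~\eqref{eq.skew}, there is therefore a single matrix $K$ with $X_m'=\re\big(X_m(K_m+K)\big)$ for all $m$.

Again by~\eqref{eq.skew}, each $Fq_l$ has imaginary trace. Since $X_3=\rmI$ is constant, we obtain $0=\re\Tr(K_3+K)=-L(v)+\re\Tr K$. Consequently
\[
L'(v)=L(v)+\sum_m\re\Tr\big(q_m(v)K_m\big).
\]
Now $\kappa_m=\log q_m(v)-v_m\rmI$. By~\eqref{eq.derivs}, the terms $\kappa_m$ contribute $-v\cdot\nabla L(v)+\sum_m\Tr(q_m\log q_m)(v)$. The last sum is bounded by $C$, because the eigenvalues of $q_m$ lie in $(0,1)$. By Lemma~\ref{lem.mass}, it remains only to show that
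\begin{equation}\label{eq.cross}
\big|\Tr\big(q_m(v)F(u)q_l(u)\big)\big|\leq\sqrt N\,\|\tilde F(u)\|\qquad\text{for }u\in W_l^m.
\end{equation}

Let $k$ be the third index, and represent $u$ by the vector with $u_k=v_k$. Then $u_m\geq v_m$ and $u_l\leq v_l$. Hence there are $a,b\geq0$ with
\[
Z:=S(v)+ae^{v_m}X_m=S(u)+be^{u_l}X_l.
\]
We bound both factors in~\eqref{eq.cross} in the norm $\|M\|_Z:=\|Z^{1/2}MZ^{-1/2}\|$.

The matrix $q_m(v)$ is self-adjoint for each of the inner products $S(v)$ and $X_m$, and hence for $Z$. So $\|q_m(v)\|_Z\leq\sqrt N$.

For the other factor, conjugate by $S(u)^{1/2}$ and work in an orthonormal eigenbasis of $Q_l(u)$, with eigenvalues $\lambda_i\in(0,1)$. The inner product $Z$ becomes $\rmI+bQ_l(u)$, so
\[
\|F(u)q_l(u)\|_Z^2=\sum_{i,j}|\tilde F_{ij}|^2\,\lambda_j^2\,\frac{1+b\lambda_i}{1+b\lambda_j}\leq\|\tilde F(u)\|^2.
\]
The Cauchy--Schwarz inequality now gives~\eqref{eq.cross}.
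\end{proof}

\begin{proof}[Proof of \eqref{eq.limit} and of Theorem~\ref{thm.main}(i) and (ii)]
Write $L_s$ for the function $L$ at time $s$, and put $\ell_s(v):=L_s(sv)/s$. Theorem~\ref{thm.estimate} says that $|\partial_s\ell_s(v)|\leq C/s^2$. So $\ell_s$ has a limit $\ell$ as $s\to\infty$, and $|\ell_s-\ell|\leq C/s$. By Lemma~\ref{lem.concave}, the array $\hive_\mu:=\inf_v(\ell(v)-\mu\cdot v)$ satisfies~\eqref{eq.limit} and is a hive.

The coefficients $c_{i0}$, $c_{0j}$ and $c_{i,N-i}/\det X_2$ are the elementary symmetric functions of the eigenvalues of $X_1$, $X_2$ and $X_2^{-1}X_1$. Lemma~\ref{lem.flow} therefore identifies the boundary. Continuity follows from the uniformity in~\eqref{eq.limit}. Homogeneity and unitary invariance are inherited from~\eqref{eq.ode}.

For block diagonal data, $R$ is block diagonal and the blocks evolve independently. Hence $\ell$ is additive under direct sums. Since $\ell(v)=\max_\mu(\hive_\mu+\mu\cdot v)$, this proves (ii).

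It remains to prove cyclic symmetry. Dilations are preserved by cyclic relabeling. They are also preserved by congruences $X_m\mapsto M^*X_mM$ with $M$ depending smoothly on $s$; each generator $K$ then becomes $M^{-1}KM+2M^{-1}M'$. Apply $M=e^{-sA/2}$ to $(X_2,X_3,X_1)$. The third matrix becomes $\rmI$, and the new $K_3^+$ is $\Psi:=e^{sA/2}\Phi_1e^{-sA/2}$. This is twice the value of $R$ on the first two new matrices, so it is skew-adjoint, smooth in $s$, and zero at $s=0$.

Now apply the unitary path with $2U'=-\Psi U$ and $U(0)=\rmI$. This makes $K_3^+=0$, so the resulting triple satisfies~\eqref{eq.gauge}. Letting $s\to0$ shows that it is the triple~\eqref{eq.triple} for the pair $(-A-B,A)$. Its determinantal polynomial is $e^{-s\Tr A}\det(xX_2+yX_3+zX_1)$, which gives the stated identity.
\end{proof}

\section{Parametrizing matrices by hives}

We first show that the Jacobian of the flow depends only on the three spectra. Put $n:=N(N-1)/2$. For a sequence $\lambda$, put
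\[
\Delta(\lambda):=\prod_{a<b}(\lambda_a-\lambda_b),\qquad
\rho(\lambda):=\frac12\sum_{a<b}(\lambda_a-\lambda_b),\qquad
j_s(\lambda):=\prod_{a<b}\frac{\sinh(s(\lambda_a-\lambda_b)/2)}{s(\lambda_a-\lambda_b)/2}.
\]
Let $dB:=\prod_adB_{aa}\prod_{a<b}d^2B_{ab}$ be Lebesgue measure on complex self-adjoint matrices. Weyl's integration formula states that
\begin{equation}\label{eq.weyl}
dB=\pi^n\Delta(\beta)V(\beta)\,d\beta\,dU,
\end{equation}
where $\beta$ is the nonincreasing spectrum and $dU$ is the uniform probability measure on its orbit. For $Y=e^{-sB}$, it follows that
\begin{equation}\label{eq.exp}
dY=s^{N^2}j_s(\beta)^2(\det Y)^N\,dB.
\end{equation}

\begin{lemma}\label{lem.jac}
For fixed $A$, the diffeomorphism $B\mapsto B_s$ has Jacobian $j_s(\gamma)/\big(j_s(\alpha)j_s(\beta)\big)$.
\end{lemma}

\begin{proof}
Put $X=e^{sA}$ and $Y=e^{-sB_s}$. The vector fields $[R,B_s]$ and $[R,Y]$ correspond under this change of variables. The density in~\eqref{eq.exp} is constant along them, so they have the same divergence. By Liouville's formula, it suffices to show that
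\begin{equation}\label{eq.div}
\operatorname{div}_Y[R(X,Y),Y]=\big(\log j_s(\gamma)-\log j_s(\alpha)-\log j_s(\beta)\big)'.
\end{equation}

The linear map $E\mapsto PEQ$ on matrices has trace $\Tr P\,\Tr Q$. In particular, $E\mapsto[R,E]$ has trace zero. Also, a term $P\,\delta Y\,Q$ in the variation of $R$ contributes
\[
\langle P,Q\rangle:=\Tr P\,\Tr(YQ)-\Tr(YP)\Tr Q
\]
to the divergence. This pairing is antisymmetric. We have $\delta G=-yG\,\delta Y\,G$, so in each of $GXGYG$ and $GYGXG$ the contributions of the two outer factors cancel. What remains is
\[
\operatorname{div}_Y[R,Y]=\int_0^\infty\!\!\int_0^\infty\big(\langle GXG,G\rangle-y\langle GXG,GYG\rangle\big)\,dx\,dy.
\]
Put $\tau_m:=\Tr q_m$. In the variables $u_1=\log x$ and $u_2=\log y$, the integrand becomes $(w_{13}\tau_2-w_{12}\tau_3)-(w_{13}w_{22}-w_{12}w_{23})$. Since $w_{22}=\tau_2-w_{12}-w_{23}$, we get
\[
\operatorname{div}_Y[R,Y]=\int_\Pi(w_{12}w_{13}+w_{12}w_{23}+w_{13}w_{23})\,du-\int_\Pi w_{12}\tau_3\,du.
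\]
The first integrand is the Hessian determinant of $L(u_1,u_2,0)$. The gradient of this function maps $\bbR^2$ diffeomorphically onto the open triangle with vertices $(0,0)$, $(N,0)$ and $(0,N)$. So the first integral is $N^2/2$.

For the second integral, put $\varphi(\tau):=\tau(N-\tau)/2$. Since $\partial_2\tau_1=\partial_1\tau_2=-w_{12}$, we have
\[
w_{12}\tau_3=-\partial_2\varphi(\tau_1)-\partial_1\varphi(\tau_2).
\]
Integrate over $[-r,r]^2$ and let $r\to\infty$. Define
\[
J(M):=\int_\bbR\varphi\big(\Tr[e^tM(\rmI+e^tM)^{-1}]\big)\,dt.
\]
The bottom and left sides of the square contribute $J(X)$ and $J(Y)$. Substitute $u_1=r+t$ on the top side and $u_2=r-t$ on the right side. Since $\varphi(\tau)=\varphi(N-\tau)$, these sides contribute the parts $t\leq0$ and $t\geq0$ of $-J(Y^{-1}X)$. In each case the integrands are dominated by a multiple of $e^{-|t|}$.

Finally,
\[
\int_\bbR\frac{e^{t+a}}{1+e^{t+a}}\cdot\frac{dt}{1+e^{t+b}}=\frac{a-b}{1-e^{b-a}}.
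\]
Summing over pairs of eigenvalues gives $J(M)=N^2/2+(\log j_s(\lambda))'$ whenever $M$ has spectrum $e^{\pm s\lambda}$. With Lemma~\ref{lem.flow}, this proves~\eqref{eq.div}.
\end{proof}

Next we introduce coordinates. Let $X=\operatorname{diag}(d_1,\dots,d_N)$ and $Y$ be positive definite. Put $p_{a,b}:=\det Y_{[a,b]}$, with empty minors equal to $1$, and define
\[
t_{ij}:=d_1\cdots d_i\;p_{i+1,i+j}.
\]
The following is a form of the classical Schur parametrization of positive definite matrices~\cite{Co}.

\begin{lemma}\label{lem.chart}
The map $(X,Y)\mapsto(\log t,\{\arg m_{ab}\}_{a<b})$ is a diffeomorphism from the pairs with $\sigma(\log t)>0$ onto the product of the set of strict hives with an $n$-torus. Angles in $\{0,\pi\}$ correspond to real $Y$. If $X=e^{sA}$ is fixed and $\log t=s\eta$, where $\eta$ has boundary $(\alpha,\hat\beta,\hat\gamma)$, then
\begin{equation}\label{eq.chart}
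(\det Y)^{-N}dY=2^{-n}s^{n+N}e^{s(\rho(\hat\beta)+\rho(\hat\gamma)-\rho(\alpha))}\,d\eta\,d\theta,
\end{equation}
where $d\eta:=\prod_{j\geq1}\prod_id\eta_{ij}$.
\end{lemma}

\begin{proof}
The array $t$ determines the $d_i$ and the $p_{a,b}$. The Desnanot--Jacobi identity gives
\[
|m_{ab}|^2=p_{a,b-1}\,p_{a+1,b}-p_{a,b}\,p_{a+1,b-1}.
\]
Positivity of the right side is the strict form of the inequality of Definition~\ref{def.hive} with $c=2$. Moreover, $m_{ab}$ equals $\pm p_{a+1,b-1}Y_{ab}$ plus a polynomial in entries closer to the diagonal. So we can solve for a unique self-adjoint $Y$, one diagonal at a time. It is positive definite because its leading minors are positive.

In this triangular system, $d^2Y_{ab}=dp_{a,b}\,d\theta_{ab}/(2p_{a+1,b-1})$. Therefore
\[
dY=2^{-n}\prod_{b=1}^Np_{1,b}\prod_{a=2}^Np_{a,N}\;\prod_{a\leq b}d\log p_{a,b}\;d\theta.
\]
The logarithm of $(\det Y)^{-N}\prod_bp_{1,b}\prod_{a\geq2}p_{a,N}$ is $s$ times
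\[
\sum_a(1-a)\hat\beta_a+\sum_a(N-a)(\hat\gamma_a-\alpha_a).
\]
Since $\sum_a(\hat\gamma_a-\alpha_a)=\sum_a\hat\beta_a$, this equals $\rho(\hat\beta)+\rho(\hat\gamma)-\rho(\alpha)$.
\end{proof}

For large triangles, these coordinates nearly agree with the coefficients $c_{ij}$ of $\det(\rmI+xX+yY)$.

\begin{lemma}\label{lem.dominant}
For each $\varepsilon>0$ there is a number $\Lambda(\varepsilon)>0$, depending only on $N$ and $\varepsilon$, with the following property. If $d_1\geq\dots\geq d_N$ and either $\log c$ or $\log t$ has slack at least $\Lambda(\varepsilon)$, then $|\log c_{ij}-\log t_{ij}|\leq\varepsilon$ for all $i$ and $j$.
\end{lemma}

\begin{proof}
First suppose that $\Lambda:=\sigma(\log c)$ is large. Below, $o(1)$ refers to $\Lambda\to\infty$, uniformly in $X$ and $Y$. Expand
\[
\det(\rmI+xX+yY)=\sum x^{|I_1|}y^{|I_2|}\det(Y_{I_2})\prod_{l\in I_1}d_l,
\]
where the sum runs over ordered partitions $(I_1,I_2,I_3)$ of $\{1,\dots,N\}$. For $x,y>0$, the normalized terms define a probability measure $P_{x,y}$ on partitions. Conditioning on the sizes $\mu=(|I_1|,|I_2|,|I_3|)$ gives a measure $P_\mu$ that does not depend on $(x,y)$. We must show that $P_\mu$ gives probability $1-o(1)$ to the partition into consecutive intervals, whose weight is $t_\mu$.

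By Cramer's rule, $P_{x,y}(l\in I_1)=xd_lG_{ll}$ and $P_{x,y}(l\in I_3)=G_{ll}$. Both are nonincreasing in $y$. We claim that if $\mu^+\in\calT$ equals $\mu+e_2-e_1$ or $\mu+e_2-e_3$, then
\begin{equation}\label{eq.mono}
P_{\mu^+}(l\in I_m)\leq P_\mu(l\in I_m)+o(1),\qquad m=1,3.
\end{equation}

To see this, write $\log c=H+\Lambda g$, so that $H$ is concave. Since $\mu$ and $\mu^+$ lie in a common small triangle, there is a $v^0$ such that both maximize $\nu\mapsto H_\nu+\nu\cdot v^0$ on $\calT$. Put $v:=(\mu+\mu^+)/2$. The function $g_\nu+\nu\cdot v=\text{const}-|\nu-v|^2/2$ is maximized exactly at $\mu$ and $\mu^+$. For a small fixed $\delta>0$, its unique maximizer becomes $\mu$ when $v$ is replaced by $v-\delta e_2$, and $\mu^+$ when $v$ is replaced by $v+\delta e_2$. So at the points $u=v^0+\Lambda(v\mp\delta e_2)$, the sizes $\mu$ and $\mu^+$ respectively have probability $1-o(1)$. These points have the same $x=e^{u_1-u_3}$, and the second has the larger $y=e^{u_2-u_3}$. This proves~\eqref{eq.mono}.

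We now induct on $j$. Adding two of the inequalities in Definition~\ref{def.hive} gives $c_{i0}^2\geq e^{2\Lambda}c_{i-1,0}\,c_{i+1,0}$. Since $c_{i0}$ is within a factor $2^N$ of $d_1\cdots d_i$, it follows that $d_{i+1}/d_i=o(1)$. This settles the case $j=0$. For sizes $(i,j+1)$, apply~\eqref{eq.mono} starting from $(i,j)$ and from $(i+1,j)$. With probability $1-o(1)$, we get $I_1\subseteq\{1,\dots,i\}$ and $I_3\subseteq\{i+j+2,\dots,N\}$. Both inclusions are equalities, by counting. This proves the lemma under the hypothesis on $\log c$.

For the other hypothesis, we may assume $\varepsilon\leq1/8$. Let $\Lambda_0>0$ be the threshold just obtained for $\varepsilon$. The set $\Omega$ of pairs with $\sigma(\log t)>\Lambda_0+1$ is connected by Lemma~\ref{lem.chart}, and the $d_i$ are decreasing on it. Consider its relatively closed subset on which $\sigma(\log c)\geq\Lambda_0$. There $\log c$ is within $1/8$ of $\log t$, so in fact $\sigma(\log c)>\Lambda_0+1/2$. Hence this subset is also open.

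It is nonempty as well. Take $3N$ vectors $\xi_{m,l}$ in general position, and put $X_m:=\sum_{l=1}^Ne^{-rl}\xi_{m,l}\xi_{m,l}^*$. By the Cauchy--Binet formula, $\sigma(\log c)=r+O(1)$ as $r\to\infty$. A congruence makes $X_3=\rmI$ and makes $X_1$ diagonal and nonincreasing, without changing the slack. For large $r$, the first part of the proof places this pair in $\Omega$. So the subset is all of $\Omega$, and $\Lambda(\varepsilon):=\Lambda_0+2$ works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.construct} and of Theorem~\ref{thm.main}(iii)]
Take $\Lambda:=\Lambda(1)$. The array $H=sh+\Lambda g$ has slack at least $\Lambda$. By Lemma~\ref{lem.chart}, Step~B is well defined and produces a pair with $\log t=H$. Lemma~\ref{lem.dominant} gives $|\log c-H|\leq1$, and then~\eqref{eq.limit} gives $|\hive(A,B)-h|\leq C/s$.

In particular, the spectra of the outputs stay bounded as $s\to\infty$. So accumulation points exist, and they have hive $h$ by continuity. If all angles are zero, then $X$, $Y$ and the whole solution of~\eqref{eq.ode} are real. This proves (iii).

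Conversely, suppose $\hive(A,B)$ is strict, and conjugate so that $A$ is diagonal and nonincreasing. By~\eqref{eq.limit}, the slack of $\log c(s)$ tends to infinity. By Lemma~\ref{lem.dominant}, for large $s$ the array $h:=(\log t-\Lambda g)/s$ is a hive within $C/s$ of $\hive(A,B)$. Step~B, applied to this hive and the angles of $e^{-sB_s}$, returns $(A,B)$. That almost every pair has a strict hive follows from (iv), which we prove next.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}(iv)]
By unitary invariance, we may fix $A=\operatorname{diag}(\alpha)$. Let $f$ be a continuous function with compact support in the set of strict hives with first side $\alpha$. We evaluate $\int f(\hive(A,B))\,dB$ by changing variables from $B$ to $Y=e^{-sB_s}$, and then to $(\eta,\theta)$.

Suppose that either $\hive(A,B)$ or $\eta=s^{-1}\log t$ lies in a fixed compact set of strict hives. By~\eqref{eq.limit} and Lemma~\ref{lem.dominant}, as $s\to\infty$ we then have, uniformly,
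\[
\hive(A,B)=\eta+O(1/s),\qquad \log c=s\eta+o(1).
\]
So for large $s$ we may restrict $\eta$ to a fixed compact neighborhood of the support of $f$.

On this neighborhood, the gaps in $\beta$ and $\gamma$ are bounded below. Each elementary symmetric function of $e^{-s\beta}$ or $e^{s\gamma}$ is therefore $1+o(1)$ times its largest term. These functions are given by the boundary coefficients of $c$, so $s(\beta-\hat\beta)\to0$ and $s(\gamma-\hat\gamma)\to0$. Now Lemma~\ref{lem.jac}, \eqref{eq.exp} and~\eqref{eq.chart} give
\[
dB=(2s)^{-n}\frac{j_s(\alpha)}{j_s(\beta)j_s(\gamma)}\,e^{s(\rho(\hat\beta)+\rho(\hat\gamma)-\rho(\alpha))}\,d\eta\,d\theta
=\big(1+o(1)\big)\,2^{-n}\frac{\Delta(\hat\beta)\Delta(\hat\gamma)}{\Delta(\alpha)}\,d\eta\,d\theta.
\]
Here we used that $j_s(\lambda)=(1+o(1))\,e^{s\rho(\lambda)}/(s^n\Delta(\lambda))$ when the gaps of $\lambda$ are bounded below. Integrating out the angles and letting $s\to\infty$ yields
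\[
\int f(\hive(A,B))\,dB=\pi^n\int f(h)\,\frac{\Delta(\beta)\Delta(\gamma)}{\Delta(\alpha)}\,dh,
\]
where on the right $(\alpha,\beta,\gamma)$ is the boundary of $h$.

The change of variables from $\{h_{0j}\}$ to $\beta$ is unimodular. Comparing with~\eqref{eq.weyl}, we conclude that for almost every $\beta$,
\[
\int f(\hive(A,B))\,dU=\int f(h)\,\frac{V(\gamma)}{V(\alpha)V(\beta)}\prod_{i,j\geq1}dh_{ij}.
\]
Both sides are continuous in $\beta$, so this holds for every strictly decreasing $\beta$. Thus the law of $\hive(A,B)$ has the stated density on the strict hives.

It remains to check that this density has total mass $1$, so that no mass lies on the other hives. For integral spectra, the integer hives with boundary $(\alpha,\beta,\gamma)$ count the multiplicity of the irreducible $\mathrm{GL}_N$-module $E_\gamma$ in $E_\alpha\otimes E_\beta$~\cite{KT99}. Hence the sum of $\dim E_\gamma$ over all integer hives with sides $\alpha$ and $\beta$ is $\dim E_\alpha\dim E_\beta$. Replace $(\alpha,\beta)$ by $(r\alpha,r\beta)$, apply Weyl's dimension formula, and let the integer $r$ tend to infinity. The sum becomes a Riemann sum, and we obtain
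\[
\int V(\gamma)\prod_{i,j\geq1}dh_{ij}=V(\alpha)V(\beta).
\]
The integral is over the polytope of hives with sides $\alpha$ and $\beta$. Each inequality of Definition~\ref{def.hive} involves one of the integration variables, namely $h_{\nu+e_1+e_2}$. So the non-strict hives form a null set, and the integral is continuous in $(\alpha,\beta)$. By homogeneity and continuity, the identity extends to all real spectra.
\end{proof}

We end by returning to eigensteps. To self-adjoint matrices $A_1,\dots,A_r$, attach the chain of hives
\[
\hive(A_1+\dots+A_{l-1},\,A_l),\qquad l=2,\dots,r.
\]
The third side of each hive is the first side of the next. When $A_l=f_lf_l^*$, each hive is determined by its boundary, and the chain is the sequence of outer eigensteps of $\{f_l\}_{l=1}^r$.

\begin{corollary}
Every chain of hives with matching sides is attached to some real symmetric matrices $A_1,\dots,A_r$. Suppose instead that the $A_l$ are independent and uniformly distributed among complex self-adjoint matrices with strictly decreasing spectra $\lambda^{(l)}$. Then their chain has density $V(\gamma)/\prod_lV(\lambda^{(l)})$, where $\gamma$ is the spectrum of $\sum_lA_l$. In particular, the chain is uniformly distributed once $\gamma$ is given.
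\end{corollary}

\begin{proof}
Realize each hive by Theorem~\ref{thm.main}(iii), and conjugate each pair so that its first matrix is the preceding partial sum. For the second claim, apply Theorem~\ref{thm.main}(iv) to each summand in turn, conditioned on the earlier ones. The partial sums almost surely have simple spectra, and the product of the densities telescopes.
\end{proof}

\end{document}
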